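\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\z}{{\mathbb Z}}
\newcommand{\q}{{\mathbb Q}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\af}{{\mathbb A}_{\mathrm f}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spn}{\operatorname{spn}}

\begin{document}

\title[Linear relations between representation numbers]{Linear relations between representation numbers of ternary quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $r(t,L)$ be the number of vectors of norm $t$ in a positive definite lattice $L$ with real Gram matrix. We determine the linear relations $\sum c_i\,r(t,L_i)=0$ between ternary lattices. They are generated by the inclusion--exclusion identities behind the Watson transformation, by relations between spinor genus averages, and by relations attached to newforms of weight two whose $L$-functions vanish to positive even order at the centre. For every $k$, all but finitely many minimal relations with $k$ terms, up to scaling, are of the first kind. In any rank $n$, we prove that a relation with $k$ terms holds for all $t$ once it holds up to $C(n,k)$ times the largest successive minimum. We also prove that these relations form finitely many linear families, each parametrized by the cone of a Euclidean Jordan algebra. In particular, the isospectral pairs of flat tori of a given dimension form finitely many such families.
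\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a positive definite ternary quadratic form, and let $r(t,f)$ be the number of $x\in\z^3$ with $f(x)=t$. An explicit formula for $r(t,f)$ is available for very few forms. Much of what is known about these numbers comes instead from identities
\begin{equation}\label{rel}
c_1r(t,f_1)+c_2r(t,f_2)+\dots+c_kr(t,f_k)=0\qquad\text{for all }t.
\end{equation}

Three sources of such identities are known. The first is the comparison of lattices on one quadratic space, vector by vector. This gives the identities attached to the Watson transformation \cite{wat} and Eichler's formula for the Hecke operators \cite{e}. It also gives the inclusion--exclusion identities by which Ju, Lee and Oh \cite[Lemma 2.5, Proposition 4.1]{jlo} extended the Watson transformation to the isotropic case. The second source is the Minkowski--Siegel formula and its refinement for spinor genera \cite{k,sp}. Averages of $r(t,f)$ over spinor genera can be computed explicitly, and there are linear relations between them. The third source was found by Gross \cite{g} (see also \cite{bs}): a central zero of a modular $L$-function can force the theta series in a genus to be linearly dependent.

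It is natural to ask whether there are any other identities, and how many there are with a given number of terms. As far as we know, complete answers exist only in the smallest cases, and they were obtained by computer. Schiemann \cite{s} proved that there is no nontrivial identity \eqref{rel} with $k=2$. Saha and Hanke \cite{sh} extended his method and showed that there is exactly one three-term identity between integral binary forms. In four or more variables the case $k=2$ is the isospectral problem for flat tori, which has continuous families of solutions \cite{cs}. Wolpert \cite{wo} proved that the forms not determined by their representation numbers lie in a countable union of linear subspaces. Suwa-Bier \cite{su} bounded the number of classes with given representation numbers in terms of the rank. See \cite{nrr} for a survey.

We shall use the language of lattices, and we allow real coefficients. A \emph{space} is a finite dimensional $\q$-vector space $V$ with a positive definite quadratic form $Q$ on $V\otimes\rr$. It is \emph{rational} if $Q(V)\subset\q$. Isometries are $\q$-linear, and $O(V)$ is the group of isometries of $V$. A \emph{lattice} on $V$ is a finitely generated subgroup $L$ spanning $V$. We put
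$$
r(t,L)=\vert\{x\in L: Q(x)=t\}\vert,\qquad \theta_L(s)=\sum_{x\in L}e^{-sQ(x)}\quad(\operatorname{Re}s>0).
$$
Let $\mathcal A_n$ be the complex vector space whose basis is the set of isometry classes $[L]$ of lattices of rank $n$. An element $\sum c_i[L_i]$ is a \emph{relation} if $\sum c_i\theta_{L_i}=0$, that is, if $\sum c_ir(t,L_i)=0$ for all $t\ge0$. The relations form a subspace $\mathcal R_n$. The \emph{length} of a relation is the number of classes in its support. A nonzero relation is \emph{minimal} if no nonzero relation has a strictly smaller support. Minimal relations span $\mathcal R_n$. Each of them is determined by its support up to a constant factor, and it is a multiple of a relation with integer coefficients. To \emph{scale} a relation is to multiply all of its quadratic forms by the same positive number.

Let $\mathcal W_n\subset\mathcal R_n$ be the space of relations of the first kind, which we call Watson relations (Definition \ref{watson}). Our main results say that the three known sources account for everything, and that the first one accounts for almost every short relation.
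\begin{itemize}
\item For every $k$, up to scaling and constant factors, only finitely many minimal relations of length $k$ between ternary lattices lie outside $\mathcal W_3$. After scaling, each of them involves only integral lattices. Between binary lattices there are no exceptions at all (Theorem \ref{main}).
\item We have $\mathcal R_3=\mathcal W_3+\mathcal S+\mathcal G$. Here $\mathcal S$ is spanned by the relations between spinor genus averages, and $\mathcal G$ by the relations attached to newforms of weight two with root number $+1$ and vanishing central value (Theorem \ref{all}). None of the three summands can be omitted.
\end{itemize}

In Section 2 we study Watson relations. In Section 3 we prove two theorems which hold in every rank $n$. The first says that a relation of length $k$ holds for all $t$ as soon as it holds up to $C(n,k)$ times the largest successive minimum of the lattices involved (Theorem \ref{sturm}). For $(n,k)=(3,2)$ this is due to Schiemann. The bound given by the theory of modular forms applies only to integral lattices and grows at least linearly with the level. The second theorem says that the relations of length $k$ form finitely many linear families (Theorem \ref{finite}), and each of these families is a Jordan algebra (Proposition \ref{jordan}). Thus, for reduced forms, Wolpert's countable union can be replaced by a finite one (Corollary \ref{iso}). In Section 4 we apply these results to ternary lattices. The proofs use no computation, but they give no effective bound for $C(n,k)$ or for the finite sets.

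Several ideas are borrowed. The coordinates in Lemma \ref{chart} come from toroidal compactifications; Peterzil and Starchenko \cite{ps} used such coordinates to prove that theta functions are definable in an o-minimal structure. Specialization as in Lemma \ref{special} is used in \cite{wo} and \cite{ot}. That a linear space of symmetric matrices with a linear space of inverses is a Jordan algebra is due to Jensen \cite{j}. Finally, the passage from Theorem \ref{main} to Theorem \ref{all} rests on Waldspurger's work on the Shimura correspondence, which is recalled in Section 4.

We write $\one_X$ for the characteristic function of a set $X$, $o(L)$ for the order of the isometry group of $L$, and $\af$ for the ring of finite adeles of $\q$. For a lattice $L$ of rank $n$, $\mu(L)$ is the least $t$ such that the vectors of $L$ with $Q(x)\le t$ span a space of dimension $n$.

\section{Watson relations}

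Let $p$ be a prime and let $M\subset L$ be lattices with $L/M\simeq\z/p\z\oplus\z/p\z$. There are $p+1$ lattices strictly between $M$ and $L$, and every vector of $L$ outside $M$ lies in exactly one of them. Hence
\begin{equation}\label{ie}
\one_L+p\one_M=\sum_{M\subsetneq N\subsetneq L}\one_N.
\end{equation}

\begin{defn}\label{watson}
The space $\mathcal W_n\subset\mathcal R_n$ of \emph{Watson relations} is spanned by the elements
$$
[L]+p[M]-\sum_{M\subsetneq N\subsetneq L}[N],
$$
where $p$ is any prime and $M\subset L$ are lattices of rank $n$ as above.
\end{defn}

Let $V$ be a space of dimension $n$. We denote by $S(V)$ the space of functions $V\to\cc$ which are supported on some lattice and invariant under translation by some lattice. These are the same as the locally constant functions with compact support on $V\otimes\af$. The group $O(V)$ acts on $S(V)$ by $(g\varphi)(x)=\varphi(g^{-1}x)$. Let $S^0(V)$ be the span of the functions $\one_L$, and put
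$$
I(V)=\operatorname{span}\{\varphi-g\varphi:\varphi\in S(V),\ g\in O(V)\}.
$$

\begin{lem}\label{coinv}
The space $S^0(V)$ consists of the functions in $S(V)$ that are invariant under scalar multiplication by $\widehat\z^\times$. For lattices $L_1,\dots,L_k$ on $V$, we have
$$
\sum c_i[L_i]\in\mathcal W_n\quad\text{if and only if}\quad\sum c_i\one_{L_i}\in I(V).
$$
\end{lem}

\begin{proof}
Let $M_0\subset L_0$ be lattices on $V$. The orbits of $\widehat\z^\times$ on $L_0/M_0$ are the sets of generators of the cyclic subgroups. So the characteristic functions of the cyclic subgroups form a basis of the invariant functions on $L_0/M_0$. This proves the first assertion.

Let $F(V)$ be the vector space whose basis is the set of all lattices on $V$. We claim that the kernel $N_1$ of $F(V)\to S^0(V)$ is spanned by the elements $L+pM-\sum N$ coming from \eqref{ie}. Take an element of $N_1$, and choose $M_0\subset L_0$ so that all of its lattices lie between them. If $L/M_0$ is not cyclic, then it has a quotient $L/M\simeq\z/p\z\oplus\z/p\z$, and \eqref{ie} replaces $L$ by smaller lattices containing $M_0$. After finitely many steps only lattices with $L/M_0$ cyclic remain. Their characteristic functions are linearly independent, and the claim follows.

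The kernel $N_2$ of $F(V)\to\mathcal A_n$ is spanned by the elements $L-gL$ with $g\in O(V)$. Each generator of $\mathcal W_n$ involves only one space. Hence $\sum c_i[L_i]\in\mathcal W_n$ if and only if $\sum c_iL_i\in N_1+N_2$. This holds if and only if $\sum c_i\one_{L_i}$ is a sum of functions $\varphi-g\varphi$ with $\varphi\in S^0(V)$. Averaging over $\widehat\z^\times$ is a projection $S(V)\to S^0(V)$ which commutes with $O(V)$. So the last condition is unchanged if we allow $\varphi\in S(V)$.
\end{proof}

\begin{rmk}\label{up}
By the lemma, every identity between characteristic functions of lattices gives a Watson relation. Also, if $Q(L)\subset\z$ and $m$ is a positive integer, then the characteristic function of $\{x\in L:Q(x)\equiv0\pmod m\}$ lies in $S^0(V)$. So the function equal to $r(mt,L)$ for $t\in\z$, and to zero otherwise, is a linear combination of representation numbers of scaled sublattices of $L$. Identities which involve $r(pt,L)$ or $r(p^3t,L)$ for all integers $t$, as in \cite{jlo}, are therefore relations in our sense.
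\end{rmk}

The next proposition will be applied to cosets of binary lattices, so we state it for all of $S(P)$.

\begin{prop}\label{binary}
Let $P$ be a rational binary space and let $\varphi\in S(P)$. If $\sum_{Q(x)=t}\varphi(x)=0$ for every $t>0$, then $\varphi\in I(P)$.
\end{prop}

\begin{proof}
After scaling, $P$ is an imaginary quadratic field $K$ with its norm $N$. The group $O(P)$ contains the conjugation $\sigma$ and the multiplications by elements of norm one. Replacing $\varphi$ by $(\varphi+\sigma\varphi)/2$, we may assume that $\sigma\varphi=\varphi$. Let $\mathcal O$ be the ring of integers of $K$, let $w=\vert\mathcal O^\times\vert$, let $h$ be the class number, and put $\widehat K=K\otimes\af$.

For a continuous character $\chi=\prod\chi_{\mathfrak p}$ of $\widehat{\mathcal O}^\times$, define $e_\chi=\prod e_{\mathfrak p}$ as follows. If $\chi_{\mathfrak p}$ is trivial, then $e_{\mathfrak p}=\one_{\mathcal O_{\mathfrak p}}$. Otherwise $e_{\mathfrak p}$ is $\chi_{\mathfrak p}$, extended by zero outside $\mathcal O_{\mathfrak p}^\times$. For $a\in\widehat K^\times$, put $e_{\chi,a}(x)=e_\chi(a^{-1}x)$. Then $e_{\chi,au}=\chi(u)^{-1}e_{\chi,a}$ for $u\in\widehat{\mathcal O}^\times$. The dilates of $e_{\mathfrak p}$ by the powers of a uniformizer form a basis of the $\chi_{\mathfrak p}$-eigenspace in the Schwartz space of $K_{\mathfrak p}$. So the functions $e_{\chi,a}$ form a basis of $S(P)$ when $a$ runs through representatives of $\widehat K^\times/\widehat{\mathcal O}^\times$.

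For a character $\xi$ of finite order of $\widehat K^\times/K^\times$, define a linear map $D_\xi$ from $S(P)$ to the finite sums $\sum_{m\in\q_{>0}}b_mm^{-s}$ by
$$
D_\xi(e_{\chi,a})=\begin{cases}\xi(a)^{-1}N(\mathfrak a)^{-s}&\text{if $\xi$ restricts to $\chi$ on $\widehat{\mathcal O}^\times$},\\0&\text{otherwise},\end{cases}
$$
where $\mathfrak a$ is the ideal of $a$. We claim that, for $\operatorname{Re}s>1$,
\begin{equation}\label{tate}
\sum_{x\in K^\times}\varphi(x)N(x)^{-s}=\frac wh\sum_\xi D_\xi(\varphi)L(s,\xi^{-1}).
\end{equation}
It suffices to check this for $e_{\chi,a}$ in place of $\varphi$. If $\chi$ is nontrivial on $\mathcal O^\times$, both sides vanish. Otherwise $\chi$ has exactly $h$ extensions $\xi$. We have $e_{\chi,a}(x)\ne0$ exactly when $x\mathcal O=\mathfrak a\mathfrak b$ with $\mathfrak b$ integral and prime to the conductor of $\chi$, and then $e_{\chi,a}(x)=\xi(a)^{-1}\xi(\mathfrak b)^{-1}$ for each extension. If $\mathfrak a\mathfrak b$ is principal, it has $w$ generators. If it is not, the sum of $\xi(a)^{-1}\xi(\mathfrak b)^{-1}$ over the extensions is zero. This proves \eqref{tate}.

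By assumption the left side of \eqref{tate} vanishes. Only finitely many $D_\xi(\varphi)$ are nonzero. Choose a finite set $\Sigma$ of rational primes such that $K$ and these $\xi$ are unramified outside $\Sigma$, and all $m$ occurring in the $D_\xi(\varphi)$ are $\Sigma$-units. Write $\sum_mb_\xi(m)m^{-s}$ for the product of $D_\xi(\varphi)$ and the Euler factors of $L(s,\xi^{-1})$ above $\Sigma$. Since $\sigma\varphi=\varphi$, we have $b_{\xi\circ\sigma}=b_\xi$. Let $m$ be a $\Sigma$-unit and let $p=\mathfrak p\bar{\mathfrak p}$ be a split prime outside $\Sigma$. The coefficient of $(mp)^{-s}$ in \eqref{tate} gives
$$
0=\sum_\xi b_\xi(m)\left(\xi(\mathfrak p)^{-1}+\xi(\bar{\mathfrak p})^{-1}\right)=2\sum_\xi b_\xi(m)\xi(\mathfrak p)^{-1}.
$$
Every ray class contains such a prime $\mathfrak p$. Hence all $b_\xi(m)$ vanish, and $D_\xi(\varphi)=0$ for every $\xi$.

Now write $\varphi=\sum c_{\chi,a}e_{\chi,a}$. The terms with $\chi$ nontrivial on $\mathcal O^\times$ lie in $I(P)$, and we discard them. If the ideals of $a$ and $a'$ have the same norm and the same class, then $a'=\gamma au$ with $\gamma\in K$ of norm one and $u\in\widehat{\mathcal O}^\times$. Replacing $e_{\chi,a'}$ by $\chi(u)^{-1}e_{\chi,a}$ changes neither the class of $\varphi$ modulo $I(P)$ nor any $D_\xi(\varphi)$. So we may assume that, for each $\chi$ and each $m$, the ideals of norm $m$ which occur lie in distinct classes. Then
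$$
\sum_{N(\mathfrak a)=m}c_{\chi,a}\xi(a)^{-1}=0
$$
for all $h$ extensions $\xi$ of $\chi$. By the orthogonality of class group characters, all $c_{\chi,a}$ are zero.
\end{proof}

\section{Families of relations and Jordan algebras}

In this section $n\ge1$ and $k\ge2$ are fixed. Let $\Sym$ be the space of real symmetric $n\times n$ matrices, and write $Y[x]=x^tYx$. We identify a positive definite matrix with the lattice $\z^n$ having this Gram matrix. For a subspace $U\subset\Sym^k$, let $U^+$ be the set of tuples in $U$ all of whose components are positive definite. Products and inverses of tuples are taken componentwise.

We say that $c\in\cc^k$ \emph{solves} a positive definite tuple $Y=(Y_1,\dots,Y_k)$ if $\sum c_i\theta_{Y_i}=0$. The vectors solving $Y$ form a subspace defined over $\q$. Let $Z$ be the set of tuples for which this subspace is nonzero. A tuple in $Z$ is \emph{minimal} if any $k-1$ of its theta series are linearly independent. A \emph{family} is a subspace $U\subset\Sym^k$, defined over $\q$, such that $\emptyset\ne U^+\subset Z$. We denote by $\langle Y\rangle$ the smallest subspace defined over $\q$ which contains $Y$. For a family $U$, the tuples $X$ with $\langle X\rangle=U$ are dense in $U^+$.

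\begin{lem}\label{special}
If $c$ solves $Y$, then $c$ solves every $Y'\in\langle Y\rangle^+$. In particular, $Z$ is the union of the sets $U^+$ over the countably many families $U$.
\end{lem}

\begin{proof}
Partition $\{1,\dots,k\}\times\z^n$ into the level sets of $(i,x)\mapsto Y_i[x]$. These sets are finite, and $c$ solves $Y$ if and only if the sum of $c_i$ over each of them is zero. An equality $Y_i[x]=Y_j[y]$ is a linear equation with integer coefficients, so it holds on $\langle Y\rangle$. Hence each level set for $Y'$ is a union of level sets for $Y$.
\end{proof}

\begin{lem}\label{baire}
Let $\Gamma$ be a connected real analytic manifold and let $h:\Gamma\to\Sym^k$ be an analytic map with image in $Z$. Then $h(\Gamma)$ is contained in one family.
\end{lem}

\begin{proof}
The closed sets $h^{-1}(U)$, where $U$ is a family, cover $\Gamma$. By Baire's theorem one of them has an interior point. The linear forms defining this $U$ then vanish on $h(\Gamma)$ by the identity theorem.
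\end{proof}

We recall some facts from Minkowski's reduction theory \cite[Chapter 12]{c}. Every lattice has a reduced Gram matrix. The closure of the set of reduced matrices is the cone of all
$$
Y(a)=a_1R_1+\dots+a_NR_N,\qquad a\in\rr_{\ge0}^N,
$$
where $R_1,\dots,R_N$ are certain nonzero positive semidefinite integer matrices. There is $\kappa=\kappa(n)>0$ such that every $Y$ in this cone satisfies
\begin{equation}\label{mink}
Y[x]\ge\kappa\,Y[e_1]\,\vert x\vert^2,\qquad\text{and}\qquad\kappa\tr Y\le\mu(Y)\ \text{ if $Y$ is definite}.
\end{equation}
Here $e_1$ is the first basis vector. With the convention $0^0=1$, define
$$
\mathcal K=\Big\{q\in[0,1]^N:\prod_jq_j^{R_j[e_1]}\le e^{-1}\Big\},\qquad\vartheta_m(q)=\sum_{x\in\z^n}\prod_jq_j^{mR_j[x]}\quad(m=1,2,\dots).
$$
The set $\mathcal K$ is compact. Its points with positive coordinates are the points $e^{-a}=(e^{-a_1},\dots,e^{-a_N})$ with $a\in\rr_{\ge0}^N$ and $Y(a)[e_1]\ge1$, and $\vartheta_m(e^{-a})=\theta_{Y(a)}(m)$. On the compact set
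$$
\mathcal X=\mathcal K^k\times\{c\in\rr^k:\vert c\vert=1\}
$$
we consider the functions $F_m(q^{(1)},\dots,q^{(k)},c)=\sum_ic_i\vartheta_m(q^{(i)})$. Let $\mathcal Z\subset\mathcal X$ be the set of their common zeros. It is nonempty since $k\ge2$.

\begin{lem}\label{chart}
The functions $F_m$ are analytic on a neighbourhood of $\mathcal X$, and there is $m_0$ such that $\mathcal Z$ is the zero set in $\mathcal X$ of $F=\sum_{m\le m_0}F_m^2$. A point $(e^{-a^{(1)}},\dots,e^{-a^{(k)}},c)$ of $\mathcal X$ lies in $\mathcal Z$ if and only if $c$ solves $(Y(a^{(1)}),\dots,Y(a^{(k)}))$.
\end{lem}

\begin{proof}
Choose $\epsilon>0$ with $\epsilon\sum_jR_j[x]\le\kappa\vert x\vert^2/2$ for all $x$. Let $q^\circ\in\mathcal K$. Replacing its zero coordinates by small positive numbers, we find $e^{-a}\in\mathcal K$ with $q^\circ_j\le e^{-a_j}$ for all $j$. The open polydisc $\vert q_j\vert<e^{\epsilon-a_j}$ in $\cc^N$ contains $q^\circ$. The exponents $R_j[x]$ are nonnegative integers, and on this polydisc \eqref{mink} gives
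$$
\Big\vert\prod_jq_j^{mR_j[x]}\Big\vert\le e^{-m\kappa\vert x\vert^2/2}.
$$
So all $\vartheta_m$ are holomorphic on one open set $\Omega\supset\mathcal K$, and all $F_m$ are holomorphic on $\Omega^k\times\cc^k$. On a compact subset, the intersection of any collection of complex analytic sets coincides with the intersection of finitely many of them \cite[\S5.7]{ch}. This gives $m_0$.

For the last assertion, suppose that $c$ does not solve $Y$. Let $t$ be the least number with $b=\sum c_ir(t,Y_i)\ne0$. Then $\sum c_i\theta_{Y_i}(m)\sim be^{-mt}$ as $m\to\infty$, so some $F_m$ is nonzero at the point. The converse is clear.
\end{proof}

\begin{thm}\label{sturm}
There is a constant $C(n,k)$ with the following property. Let $L_1,\dots,L_k$ be lattices of rank $n$ and let $c\in\cc^k$. If
$$
\sum_{i=1}^kc_i\,r(t,L_i)=0\qquad\text{for }\ 0\le t\le C(n,k)\max_i\mu(L_i),
$$
then the same equality holds for all $t$.
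\end{thm}

\begin{proof}
The sets $\mathcal X$ and $\mathcal Z$ are compact and semianalytic. By the {\L}ojasiewicz inequality \cite[Theorem 6.4]{bm}, there are $\alpha,\beta>0$, depending only on $n$ and $k$, such that
\begin{equation}\label{loj}
\operatorname{dist}(P,\mathcal Z)^\alpha\le\beta F(P)\qquad\text{for all }P\in\mathcal X.
\end{equation}
We show that $C(n,k)=\alpha/\kappa$ has the required property.

Taking real and imaginary parts, we may assume that $c$ is a real unit vector. Let $Y_i=Y(a^{(i)})$ be a reduced Gram matrix of $L_i$ and put $\tau=\max_i\tr Y_i$. Since $\tr R_j\ge1$, every coordinate of $a^{(i)}$ is at most $\tau$. By \eqref{mink}, the assumed equality holds for $t\le\alpha\tau$. For large real $s$, the point
$$
P_s=(e^{-sa^{(1)}},\dots,e^{-sa^{(k)}},c)
$$
lies in $\mathcal X$. We let $s\to\infty$ with the lattices fixed. Then $F_m(P_s)=\sum c_i\theta_{Y_i}(ms)=O(e^{-\alpha\tau s})$ for each $m$, and \eqref{loj} gives
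$$
\operatorname{dist}(P_s,\mathcal Z)=O(e^{-2\tau s}).
$$
On the other hand, all $q$-coordinates of $P_s$ are at least $e^{-\tau s}$. So a point of $\mathcal Z$ nearest to $P_s$ has the form $(e^{-sa^{(1)}_s},\dots,e^{-sa^{(k)}_s},c_s)$, where $a^{(i)}_s\to a^{(i)}$ and $c_s\to c$. By Lemma \ref{chart}, $c_s$ solves the tuple $(sY(a_s^{(i)}))_i$. Hence it also solves $(Y(a^{(i)}_s))_i$, that is,
$$
\sum_ic_{s,i}\,\theta_{Y(a_s^{(i)})}(u)=0\qquad\text{for all }u>0.
$$
Letting $s\to\infty$ with $u$ fixed, we obtain $\sum c_i\theta_{Y_i}(u)=0$.
\end{proof}

\begin{rmk}
The bound is best possible up to the constant. For $a\ge1$, the lattices $\langle1,\dots,1,a\rangle$ and $\langle1,\dots,1,a+1\rangle$ have the same representation numbers for $t<a$.
\end{rmk}

Next we describe the families. Each of them is contained in a maximal one. By Poisson summation, $\theta_X(s)=(\pi/s)^{n/2}(\det X)^{-1/2}\theta_{X^{-1}}(\pi^2/s)$ for a positive definite matrix $X$. Hence, for a tuple $Y$,
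\begin{equation}\label{poisson}
c\text{ solves }Y\quad\text{if and only if}\quad\big(c_i(\det Y_i)^{-1/2}\big)_i\text{ solves }Y^{-1}.
\end{equation}
In particular, inversion preserves $Z$ and the set of minimal tuples.

\begin{prop}\label{jordan}
Let $U$ be a maximal family. Then inversion maps $U^+$ onto $U'^+$ for some family $U'$. If $B\in U^+$ is a rational tuple, then
$$
J=\{B^{-1}X: X\in U\text{ rational}\}
$$
contains $1$ and is closed under squaring. Thus $J$ is a Jordan algebra over $\q$, and it contains all powers of its elements.
\end{prop}

\begin{proof}
The set $U^+$ is convex. By \eqref{poisson} and Lemma \ref{baire}, there are families $U'$ and $U''$ such that inversion maps $U^+$ into $U'^+$, and $U'^+$ into $U''^+$. Then $U\subset U''$, so $U=U''$ by maximality. Thus inversion is a diffeomorphism from $U^+$ onto $U'^+$, and $\dim U=\dim U'$. For $X\in U$ and small $t$,
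$$
(B+tX)^{-1}=B^{-1}-tB^{-1}XB^{-1}+t^2B^{-1}XB^{-1}XB^{-1}-\cdots
$$
lies in $U'$, and so does each coefficient. The linear term and the equality of dimensions give $U'=B^{-1}UB^{-1}$. The quadratic term then gives $XB^{-1}X\in U$. So $J$ is closed under squaring, and by polarization it is closed under $(A,A')\mapsto AA'+A'A$.
\end{proof}

For $A\in J$, the component $A_i$ is self-adjoint with respect to $B_i$. So the Jordan algebra $J\otimes\rr$ is Euclidean. Multiplication by $B$ identifies its symmetric cone, which consists of the elements with positive eigenvalues, with $U^+$.

\begin{prop}\label{det}
Suppose that the maximal family $U$ contains a minimal tuple $Y$, solved by $c\ne0$.
\begin{enumerate}
\item The vector $c$ solves every $X\in U^+$. If $\langle X\rangle=U$, then only the multiples of $c$ solve $X$.
\item There are $d_i\in\q^\times$ such that $\det X_i=d_i^2\det X_1$ for all $X\in U$.
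\item For $A\in J\otimes\rr$, the components $A_1,\dots,A_k$ have the same characteristic polynomial, and $A$ is determined by $A_1$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $Y$ is minimal, only the multiples of $c$ solve it, no $c_i$ is zero, and we may take $c\in\q^k$. If $\langle X\rangle=U$, then some nonzero vector solves $X$, and every such vector solves all of $U^+$ by Lemma \ref{special}. This proves (1); the maximality of $U$ was not used.

The tuple $Y^{-1}\in U'^+$ is also minimal. By (1) for $U'$, there is $c'\in(\q^\times)^k$ which solves every tuple in $U'^+$. Let $X\in U^+$ with $\langle X\rangle=U$. By \eqref{poisson}, the vector $(c'_i(\det X_i)^{1/2})_i$ solves $X$, so it is a multiple of $c$. This gives the equality in (2), with $d_i=c_ic_1'/(c_1c_i')$, on a dense subset of $U^+$. It is a polynomial identity, so it holds on $U$.

For $A=B^{-1}X$, the polynomial $\det(t-A_i)=\det(tB_i-X_i)/\det B_i$ is independent of $i$ by (2). If $A_1=0$, then each $A_i$ is nilpotent and self-adjoint, so $A=0$.
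\end{proof}

\begin{thm}\label{finite}
There are finitely many maximal families $U_1,\dots,U_r\subset\Sym^k$ such that a tuple of reduced matrices has linearly dependent theta series if and only if it lies in one of them. In the minimal relations $\sum c_i[L_i]\in\mathcal R_n$ of length $k$, the ratios $c_i/c_j$ and $\det L_i/\det L_j$ take only finitely many values.
\end{thm}

\begin{proof}
Let $\mathcal Z^+$ be the set of points of $\mathcal Z$ whose $q$-coordinates are all positive. By Lemma \ref{chart}, it is a bounded semianalytic subset of $\rr^{kN+k}$. Hence it is a finite union of connected analytic submanifolds \cite[Corollary 2.11]{bm}. The analytic map
$$
(e^{-a^{(1)}},\dots,e^{-a^{(k)}},c)\longmapsto(Y(a^{(1)}),\dots,Y(a^{(k)}))
$$
sends $\mathcal Z^+$ into $Z$. By Lemma \ref{baire}, its image lies in finitely many families, which we enlarge to maximal ones. The image contains a positive multiple of every tuple of reduced matrices in $Z$. This proves the first assertion. The second follows from Proposition \ref{det}.
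\end{proof}

\begin{cor}\label{iso}
For every $n$ there are finitely many subspaces $W_j\subset\Sym$ and linear maps $T_j:W_j\to\Sym$, all defined over $\q$, with the following properties.
\begin{enumerate}
\item Two lattices of rank $n$ with reduced Gram matrices $X$ and $X'$ have the same theta series if and only if $X\in W_j$ and $X'=T_j(X)$ for some $j$.
\item The positive definite matrices $X\in W_j$ form a symmetric cone. For each of them, $T_j(X)$ is positive definite and has the same theta series as $X$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $k=2$. Theta series have constant term $1$, so $Z$ is the set of pairs with equal theta series, and all of these pairs are minimal. By Proposition \ref{det}(3), each $U_j$ in Theorem \ref{finite} is the graph of a linear map $T_j$, and $T_j$ preserves positive definiteness.
\end{proof}

Two flat tori are isospectral exactly when their lattices have the same theta series. So the corollary describes the isospectral pairs in each dimension by a finite list. It contains the theorem of Suwa-Bier \cite{su}, since the number of classes with a given theta series is at most the number of maps $T_j$.

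\section{Relations between ternary quadratic forms}

We keep the notation of Section 3. We first show that a minimal relation between ternary lattices which can be deformed is a Watson relation.

\begin{prop}\label{deform}
Let $U$ be a maximal family containing a minimal tuple solved by $c\ne0$. Assume that $n=2$, or that $n=3$ and $\dim U\ge2$. Then $\sum c_i[Y_i]\in\mathcal W_n$ for every $Y\in U^+$.
\end{prop}

\begin{proof}
Let $B$ and $J$ be as in Proposition \ref{jordan}. Fix $X\in U^+$ with $\langle X\rangle=U$, and let $V_i$ be the space $\q^n$ with the form $X_i$. For $x\in V_i$ and $y\in V_j$, the equality $X_i[x]=X_j[y]$ holds if and only if it holds for all tuples in $U$, that is,
\begin{equation}\label{values}
x^tB_iA_ix=y^tB_jA_jy\qquad\text{for all }A\in J.
\end{equation}
In particular, an isometry $V_i\to V_j$ is also an isometry from $Y_i$ to $Y_j$ for every $Y\in U^+$.

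Put $V=V_1$ and $H=\{j:V_j\simeq V\}$. For $j\in H$, let $L_j$ be the image of $\z^n$ under a fixed isometry $V_j\to V$, and put $\varphi=\sum_{j\in H}c_j\one_{L_j}$. It suffices to prove that $\varphi\in I(V)$. Indeed, we then have $\sum_{j\in H}c_j\theta_{X_j}=0$, so $H=\{1,\dots,k\}$ by Proposition \ref{det}(1). Moreover, $O(V)$ preserves the form $Y_1$, and $L_j$ with this form is isometric to $Y_j$. So Lemma \ref{coinv}, applied to $\q^n$ with the form $Y_1$, gives the proposition.

In each of the cases below we shall find a nonzero real polynomial $h$ on $V$ with the following property.
\begin{enumerate}
\item[$(*)$] If $x\in V$, $y\in V_j$, $h(x)\ne0$ and $X_1[x]=X_j[y]$, then some isometry $V\to V_j$ maps $x$ to $y$.
\end{enumerate}
Given $(*)$, the equality $\sum c_jr(t,X_j)=0$ at $t=X_1[x]$ becomes
\begin{equation}\label{orbit}
\sum_{y\in O(V)x}\varphi(y)=0\qquad\text{whenever }h(x)\ne0.
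\end{equation}

\emph{Case 1: some $A\in J$ has $n$ distinct eigenvalues.} The algebra $E=\q[A]$ is a product of fields and is contained in $J$. By Proposition \ref{det}(3), each $V_i$ is a free $E$-module of rank one, and we identify it with $E$. Since $A_i$ is self-adjoint, $x^tB_iy=\operatorname{Tr}_{E/\q}(\beta_ixy)$ for some $\beta_i\in E^\times$. If $X_1[x]=X_j[y]$, then \eqref{values} for the elements of $E$ gives $\beta_1x^2=\beta_jy^2$. So if $x\in E^\times$, then $y=\gamma x$, where $\gamma$ is one of the finitely many solutions in $E$ of $\gamma^2=\beta_1/\beta_j$. For each pair $(j,\gamma)$, either multiplication by $\gamma$ is an isometry $V\to V_j$, or $X_j[\gamma x]-X_1[x]$ is a nonzero polynomial in $x$. Let $h$ be the product of these nonzero polynomials and $N_{E/\q}(x)$. Then $(*)$ holds.

Let $\Gamma$ be the finite group of those $\gamma\in E$ with $\gamma^2=1$ which act as isometries of $V$. If $h(x)\ne0$, the argument above shows that $O(V)x=\Gamma x$, and $\Gamma$ acts freely on this orbit. By \eqref{orbit}, the function $\sum_{\gamma\in\Gamma}\gamma\varphi$ vanishes wherever $h$ does not. This function is constant on the cosets of some lattice, and $h$ does not vanish identically on any coset. So it is zero, and
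$$
\varphi=\frac1{\vert\Gamma\vert}\sum_{\gamma\in\Gamma}(\varphi-\gamma\varphi)\in I(V).
$$

\emph{Case 2: $n=3$ and no element of $J$ has three distinct eigenvalues.} A nonscalar element of $J$ then has a double and a simple eigenvalue, and both are rational. So it equals $a+be$, where $a,b\in\q$ and $e\in J$ is a tuple of projections of rank one. Such an element exists because $\dim U\ge2$. If $e'\ne e$ were another such tuple in $J$, then $e_1-e_1'$ would be a nonzero self-adjoint operator with trace zero and determinant zero. It would have three distinct eigenvalues. Hence $J=\q e+\q(1-e)$.

Let $P_i$ and $\ell_i$ be the kernel and the image of $e_i$. We regard them as rational spaces with the form $B_i$, of dimensions two and one. By \eqref{values}, $X_1[x]=X_j[y]$ means that the components of $x$ and $y$ in $P_1$ and $P_j$ have the same norm $a$, and that their components in $\ell_1$ and $\ell_j$ have the same norm $b$. Let $h(x)$ be the product of the norms of the two components of $x$. If $ab\ne0$, then these components extend to orthogonal bases in which
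$$
\ell_1\simeq\langle b\rangle\simeq\ell_j,\qquad P_1\simeq\langle a,ab\det B_1\rangle,\qquad P_j\simeq\langle a,ab\det B_j\rangle.
$$
By Proposition \ref{det}(2), $\det B_j/\det B_1$ is a rational square. So $(*)$ holds.

The group $O(V)$ contains $O(P_1)\times O(\ell_1)$. Let $\varphi'$ be the average of $\varphi$ over $O(\ell_1)=\{\pm1\}$, so that $\varphi-\varphi'\in I(V)$. For $z\in\ell_1$, define $\varphi_z\in S(P_1)$ by $\varphi_z(x)=\varphi'(x+z)$. If $z\ne0$, then \eqref{orbit} says that $\varphi_z$ satisfies the hypothesis of Proposition \ref{binary}. Hence $\varphi_z\in I(P_1)$. Choose a lattice $\Lambda$ on $\ell_1$ under which $\varphi'$ is invariant. Then $\varphi'$ is a finite sum $\sum_z\varphi_z\otimes\one_{z+\Lambda}$, in which the coset representatives $z$ may be taken nonzero. Therefore $\varphi'\in I(V)$.

\emph{Case 3: $n=2$ and $J=\q$.} Here $X$ is a multiple of $B$. As in Case 2, two binary spaces with the same determinant and a common nonzero value are isometric, and $(*)$ holds with $h(x)=B_1[x]$. So $\varphi\in I(V)$ by \eqref{orbit} and Proposition \ref{binary}. These three cases cover all possibilities.
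\end{proof}

\begin{thm}\label{main}
\begin{enumerate}
\item Every relation between binary lattices is a Watson relation.
\item Every minimal relation between ternary lattices which is not a Watson relation can be scaled to a relation between integral lattices whose determinants lie in one square class.
\item For every $k$ there are only finitely many minimal relations of length $k$ in $\mathcal R_3$ outside $\mathcal W_3$, up to scaling and constant factors.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\sum_{i=1}^kc_i[L_i]$ be a minimal relation. The reduced Gram matrices of the $L_i$ form a minimal tuple $Y$, which lies in one of the maximal families $U_j$ of Theorem \ref{finite}. For $n=2$, Proposition \ref{deform} gives (1). If $n=3$ and the relation is not in $\mathcal W_3$, then $\dim U_j=1$ by the same proposition. So $Y$ is a multiple of an integral tuple which depends only on $U_j$. Together with Proposition \ref{det}(2), this proves (2) and (3).
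\end{proof}

\begin{exam}\label{hex}
Let $L$ be the lattice of $x^2+xy+y^2$. The three lattices strictly between $2L$ and $L$ are all isometric to $\langle1,3\rangle$. So
$$
[L]+2[2L]-3[\langle1,3\rangle]\in\mathcal W_2.
$$
This is the three-term relation of \cite{sh}. Adding a summand $\langle a\rangle$ to each lattice gives a continuous family of minimal relations in $\mathcal W_3$.
\end{exam}

It remains to explain the relations outside $\mathcal W_3$. Let $V$ be a rational ternary space and put $G=SO(V)$. Let $\mathcal C(V)$ be the space of locally constant functions on the compact space $G(\q)\backslash G(\af)$, which we give its invariant probability measure. The group $G$ is the multiplicative group of a definite quaternion algebra modulo its centre. By \cite{jl}, $\mathcal C(V)$ is a direct sum of pairwise nonisomorphic irreducible representations $\pi$ of $G(\af)$. Those of dimension one factor through the spinor norm. Each of the others corresponds to a newform $f_\pi$ of weight two and trivial character, and we call these \emph{cuspidal}. Their local components are tempered, and $\vert a_p(f_\pi)\vert\le2\sqrt p$.

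For a lattice $L$ on $V$ and $F\in\mathcal C(V)$, define
$$
[L,F]=\int_{G(\q)\backslash G(\af)}F(g)\,[gL]\,dg\in\mathcal A_3.
$$
This is a linear combination of the classes in the genus of $L$. If $F\in\pi$ and $\dim\pi=1$, then it is a linear combination of \emph{spinor genus averages} $\sum_{[M]\in\spn(L')}[M]/o(M)$.

\begin{defn}
Let $\mathcal S$ be the span of all scalings of those relations which are linear combinations of spinor genus averages. Let $\mathcal G$ be the span of all scalings of the elements $[L,F]$, where $F$ lies in a cuspidal $\pi$ such that $f_\pi$ has root number $+1$ and $L(f_\pi,1)=0$.
\end{defn}

We recall the facts that we need. Let $\mathrm{Mp}$ be the metaplectic cover of $SL_2(\af)$. It acts on the space $\mathcal M$ of holomorphic modular forms of weight $3/2$ of all levels. It also acts on $S(V)$ by the Weil representation, which commutes with $G(\af)$. The map $\varphi\mapsto\theta_\varphi=\sum_{x\in V}\varphi(x)e^{2\pi iQ(x)z}$ from $S(V)$ to $\mathcal M$ is $\mathrm{Mp}$-equivariant. For a cuspidal $\pi$, let $\Theta(V,\pi)$ be the space of $G(\af)$-coinvariants of $S(V)\otimes\pi$. There is an $\mathrm{Mp}$-equivariant map
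$$
\theta:\Theta(V,\pi)\to\mathcal M,\qquad\varphi\otimes F\mapsto\int F(g)\,\theta_{g\varphi}\,dg,
$$
and $\theta(\one_L\otimes F)$ is the theta series of $[L,F]$.
\begin{enumerate}
\item[(a)] The representation $\Theta(V,\pi)$ is irreducible. As $V$ runs through the isometry classes with a fixed determinant modulo squares, different pairs $(V,\pi)$ give nonisomorphic representations.
\item[(b)] The isometry $-1$ of $V$ acts on $\Theta(V,\pi)$, through $S(V)$, as multiplication by the root number of $f_\pi$.
\item[(c)] The map $\theta$ is nonzero if and only if $L(f_\pi,1)\ne0$.
\item[(d)] Let $L$ be integral and let $F\in\pi$. For almost all primes $p$, the Hecke operator $T(p^2)$ multiplies the theta series of $[L,F]$ by $a_p(f_\pi)$ if $\pi$ is cuspidal, and by $\pm(p+1)$ if $\dim\pi=1$. The operator depends only on $p$ and the square class of $\det V$.
\end{enumerate}
Statements (a), (b) and (c) are Waldspurger's description of the Shimura correspondence \cite{w1,w2}. The first two are products of local statements, for which see also \cite{gs} and \cite{gt}. These say that the full theta lift of a tempered representation is irreducible, that the local correspondence is injective, and that $-1$ acts on the lift by the local root number if $V_p$ is isotropic and by its negative otherwise. Statement (d) is Eichler's commutation relation \cite{e}. Note that $\mathcal G\subset\mathcal R_3$ by (c).

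\begin{thm}\label{all}
We have $\mathcal R_3=\mathcal W_3+\mathcal S+\mathcal G$.
\end{thm}

\begin{proof}
Let $\rho=\sum c_i[L_i]$ be a minimal relation outside $\mathcal W_3$. By Theorem \ref{main}, we may assume that the $L_i$ are integral and that their determinants lie in one square class. Choose one space $V$ in each isometry class that occurs, and realize the $L_i$ on these spaces. Let $K_i$ be the stabilizer of $L_i$ in $G(\af)$, and let $F_i$ be the multiple of the characteristic function of $G(\q)K_i$ with integral one. Then $[L_i]=[L_i,F_i]$. Write $F_i$ as a finite sum $\sum_\pi F_{i,\pi}$ with $F_{i,\pi}\in\pi$. This gives
$$
\rho=\rho_0+\sum_{V}\sum_{\pi\text{ cuspidal}}\rho_{V,\pi},\qquad\rho_{V,\pi}=\sum_{L_i\subset V}c_i[L_i,F_{i,\pi}],
$$
where $\rho_0$ is a linear combination of spinor genus averages. The theta series of $\rho_{V,\pi}$ is $\theta(v_{V,\pi})$, where
$$
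v_{V,\pi}=\sum_{L_i\subset V}c_i\,\one_{L_i}\otimes F_{i,\pi}\in\Theta(V,\pi).
$$
Apply $T(p^2)^2-(p+1)^2$ to the theta series of $\rho$, for a large prime $p$. By (d),
$$
\sum_{V,\pi}\left(a_p(f_\pi)^2-(p+1)^2\right)\theta(v_{V,\pi})=0,
$$
and none of the scalar factors is zero. By (a), the sum of the subspaces $\theta(\Theta(V,\pi))$ of $\mathcal M$ is direct. Hence every $\theta(v_{V,\pi})$ vanishes. It follows that $\rho_0$ is a relation, so $\rho_0\in\mathcal S$.

Now fix $(V,\pi)$. If $f_\pi$ has root number $+1$ and $L(f_\pi,1)=0$, then $\rho_{V,\pi}\in\mathcal G$. In the other cases $v_{V,\pi}=0$. Indeed, if the root number is $-1$, this follows from (b), because the functions $\one_{L_i}$ are even. If $L(f_\pi,1)\ne0$, then $\theta$ is injective by (a) and (c).

For $\varphi\in S(V)$, the class of $g\varphi$ modulo $I(V)$ is a locally constant function of $g\in G(\q)\backslash G(\af)$. So we may define
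$$
S(V)\otimes\pi\to S(V)/I(V),\qquad\varphi\otimes F\mapsto\int F(g)\,g\varphi\,dg.
$$
This map is $G(\af)$-invariant, so it factors through $\Theta(V,\pi)$. If $\rho_{V,\pi}=\sum b_M[M]$, then it sends $v_{V,\pi}$ to the class of $\sum b_M\one_M$. Therefore $v_{V,\pi}=0$ implies $\rho_{V,\pi}\in\mathcal W_3$, by Lemma \ref{coinv}.
\end{proof}

Example \ref{hex}, with $a$ irrational, shows that $\mathcal W_3$ cannot be omitted from the theorem. The next two examples show the same for $\mathcal S$ and $\mathcal G$.

\begin{exam}
Let $s(t)$ be the number of representations of $t$ as a sum of three squares. For all integers $t\ge0$,
$$
s(9t)-3s(t)=2r(t,x^2+xy+y^2+3z^2)-4r(t,4x^2+4xy+4y^2+3z^2);
$$
see \cite{bj}. By Remark \ref{up}, this is a relation. Its left side lives on the space $\langle1,1,1\rangle$ and its right side on the nonisometric space $\langle1,3,3\rangle$. Neither side is zero. On the other hand, the part of an element of $\mathcal W_3+\mathcal G$ which lives on any one space is again a relation. So this relation does not lie in $\mathcal W_3+\mathcal G$.

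Berkovich and Jagy \cite{bj} give such a formula for $s(p^2t)-ps(t)$ for every odd prime $p$, with right side on a space anisotropic at $p$. Hence there are infinitely many minimal relations outside $\mathcal W_3$ up to scaling, and Theorem \ref{main}(3) is false without a bound on the length.
\end{exam}

\begin{exam}
Let $V$ be the space of pure quaternions in the algebra ramified at $389$ and $\infty$. The lattices $L_{\mathcal O}=V\cap(\z+2\mathcal O)$, where $\mathcal O$ is a maximal order, form a genus. The elliptic curve of conductor $389$ and rank two gives a nonzero element $\rho\in\mathcal G$ supported on this genus \cite{g}. We show that $\rho\notin\mathcal W_3+\mathcal S$.

Suppose otherwise. Keeping only the classes on $V$, we have $\rho=w+\rho_0$, where $w\in\mathcal W_3$ and $\rho_0$ is a combination of spinor genus averages. For a large prime $p$, let $N_p$ replace each lattice by the sum of its $p$-neighbours. This changes lattices only at $p$, so $N_p^2w\in\mathcal W_3$. Also $N_p^2\rho_0=(p+1)^2\rho_0$ and $N_p\rho=a_p\rho$. It follows that $\rho\in\mathcal W_3$.

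However, the classes in this genus are linearly independent modulo $\mathcal W_3$. To see this, fix $\mathcal O$. For every prime $p$, choose $\alpha_p\in\mathcal O_p$ generating the ring of integers of the unramified quadratic extension of $\q_p$, and put $x=(\alpha_p-\bar\alpha_p)_p\in V\otimes\af$. The only maximal order containing $\alpha_p$ is $\mathcal O_p$. So $L_{\mathcal O}$ is the only lattice in the genus whose completion contains $x$. The stabilizer of each $x_p$ is compact. Hence, for $\varphi\in S(V)$, the adelic isometries $g$ with $\varphi(gx)\ne0$ lie in a compact set, and $\sum_{\gamma\in O(V)}\varphi(\gamma x)$ is a finite sum. It defines a linear form on $S(V)$ which vanishes on $I(V)$. For $M$ in the genus, its value at $\one_M$ is $o(M)$ if $M\simeq L_{\mathcal O}$, and zero otherwise. The independence now follows from Lemma \ref{coinv}.
\end{exam}

\end{document}
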